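\documentclass[11pt]{article}
\usepackage{amsthm,geometry,amssymb,amsmath,cite,hyperref,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\exc}{{\rm exc}}
\newcommand{\vol}{{\rm vol}}

\title{Reconfiguring triangulations of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For two triangulations $T$ and $T'$ of a $3$-manifold, the {\it excess height} is the least $h$ such that Pachner moves lead from $T$ to $T'$ through triangulations with at most $\max\{|T|,|T'|\}+h$ tetrahedra. Burton conjectured that every one-vertex triangulation of the $3$-sphere with at least three tetrahedra can be made smaller with excess height at most $2$. We show that no constant suffices. Every closed orientable $3$-manifold, including the $3$-sphere, has one-vertex triangulations with arbitrarily many tetrahedra $n$ from which no smaller one-vertex triangulation can be reached with excess height below $c\sqrt{n}$, where $c>0$ is absolute. We also construct cusped hyperbolic manifolds with two minimum ideal triangulations whose excess height is linear in their size.
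\end{abstract}

\section{Introduction}

All $3$-manifolds in this paper are connected, orientable, and piecewise linear. A {\it triangulation} $T$ of a closed $3$-manifold $M$ consists of $|T|$ tetrahedra whose faces are glued in pairs so that the result is $M$. It need not be a simplicial complex, and it may have only one vertex. A {\it $2$-$3$ move} replaces two distinct tetrahedra with a common face by three tetrahedra around a new edge. A {\it $1$-$4$ move} cones a tetrahedron from a new interior vertex. These two moves and their inverses are the {\it Pachner moves}. Given triangulations $T$ and $T'$ of $M$, let $t$ be least such that some sequence of Pachner moves leads from $T$ to a copy of $T'$ and never uses more than $t$ tetrahedra. The {\it excess height} is
$$\exc(T,T')=t-\max\{|T|,|T'|\}.$$

By theorems of Matveev \cite{ma} and Piergallini \cite{pi}, any two one-vertex triangulations of $M$ with at least two tetrahedra are connected by $2$-$3$ and $3$-$2$ moves. For the $3$-sphere, Mijatovi\'c \cite{mi} showed that $2^{O(n^2)}$ Pachner moves turn a triangulation with $n$ tetrahedra into a standard one. Burton \cite{bu1,bu2} found that two extra tetrahedra suffice to simplify every triangulation in a large census, and conjectured this for all one-vertex triangulations of the $3$-sphere with $n\geq 3$. There is a parallel question about extra crossings under Reidemeister moves. Burton et al.~\cite{buetal} give unknot diagrams that need three extra crossings, and Lunel, de Mesmay, and Spreer \cite{lumesp} give diagrams of split links that need $\Omega(\sqrt{n})$. Hard diagrams and triangulations are also the subject of the recent preprint \cite{hard}. We know of no earlier lower bound on the excess height that grows with $n$.

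Our main result disproves Burton's conjecture, also when $2$ is replaced by any other constant and extra vertices are permitted along the way.

\begin{theorem}\label{theorem1}
For some absolute constant $c>0$, every closed $3$-manifold $M$ has arbitrarily large one-vertex triangulations $T$ such that
$$\exc(T,T')\geq c\sqrt{|T|}$$
for every one-vertex triangulation $T'$ of $M$ with $|T'|<|T|$.
\end{theorem}

The plan of the proof comes from the lower bound of Rautenbach and Redl \cite{rare} for reconfiguring dominating sets in a toroidal grid. They start from a dominating set that covers every vertex exactly once, and stop when a fixed fraction of it has changed. By isoperimetry, the changed part has a long boundary. This boundary forces many {\it inefficient} vertices, whose neighborhoods overlap, and double counting converts overlap into size. Here regular ideal tetrahedra take the place of neighborhoods, and hyperbolic volume takes the place of the order of the graph. Bounding the number of tetrahedra by volume is due to Thurston \cite{th}, and was applied to flips by Sleator, Tarjan, and Thurston \cite{sltath}. Our knot is a spherical version of the triaxial weave of \cite{chkopu1}, and we count the tetrahedra beside a normal surface as in the crushing procedure of Jaco and Rubinstein \cite{jaru}.

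We do not know whether $\sqrt{|T|}$ is the right order for a fixed manifold. If the manifold may vary, the same plan gives more. An {\it ideal triangulation} of a cusped hyperbolic $3$-manifold is a gluing of tetrahedra that yields the manifold once the vertices are deleted. For ideal triangulations we define $\exc$ using $2$-$3$ and $3$-$2$ moves.

\begin{theorem}\label{theorem2}
For some constant $c>0$ and arbitrarily large $n$, there is a cusped hyperbolic $3$-manifold with two ideal triangulations $T$ and $T'$, both with the minimum possible number $n$ of tetrahedra, such that
$$\exc(T,T')\geq cn.$$
\end{theorem}

Sections \ref{sec2} and \ref{sec3} contain the proofs.

\section{Proof of Theorem \ref{theorem1}}\label{sec2}

Let $v_3$ be the volume of the regular ideal tetrahedron, which is the unique ideal tetrahedron of maximum volume. Our triangulation will have $n$ tetrahedra and will contain a torus bounding a knot exterior of volume $nv_3-O(\log n)$. While this torus can be kept normal, the triangulation cannot become much smaller. We show that it can be kept normal until $\Omega(\sqrt{n})$ tetrahedra have been added. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, except in $O_M(1)$.

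We begin with two lemmas on volume. Let $X$ be a compact $3$-manifold whose interior is a cusped hyperbolic manifold $\mathbb{H}^3/\Gamma$ of finite volume. Let $\widehat{X}$ arise by collapsing each boundary torus to a point, called a {\it cusp}. Thus $\widehat{X}$ is the quotient by $\Gamma$ of $\mathbb{H}^3$ together with the parabolic fixed points, and lifts refer to this space. A {\it decomposition} is a finite cell structure on $\widehat{X}$, with the cusps among its vertices, in which every $3$-cell is a tetrahedron or has at most three corners. Here a {\it corner} is a vertex of a cell before identifications.

Join each vertex that is not a cusp to a cusp by a fixed path. Every corner of a lifted cell now has a parabolic fixed point as its {\it label}. The {\it straightening} of a lifted tetrahedron is the convex hull of its labels. If the straightening has non-zero volume, then the tetrahedron is {\it positive} or {\it negative} according to orientation. The {\it private volume} of a positive tetrahedron is the volume of the part of its straightening that lies in the straightening of no other positive lifted tetrahedron. For $0<\delta<v_3$, a tetrahedron is {\it efficient} if it is positive and has private volume at least $v_3-\delta$.

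\begin{lemma}\label{lemma1}
If a decomposition has at most $n$ tetrahedra, then $nv_3\geq \vol(X)$, and at least
$n-\frac{2}{\delta}\big(nv_3-\vol(X)\big)$
of its tetrahedra are efficient.
\end{lemma}
\begin{proof}
Equivariantly and in order of increasing dimension, map every lifted cell into the convex hull of its labels. The space of lifts is contractible, and $\Gamma$ acts freely away from the parabolic fixed points. Hence the induced self-map of $\widehat{X}$ is homotopic to the identity and has degree one. All cells other than the positive and negative tetrahedra have images of volume zero. So, if $\mu_+$ and $\mu_-$ count how often a point is covered by positive and by negative tetrahedra, then $\mu_+-\mu_-=1$ almost everywhere.

With $\nu=\int\mu_-$, this gives $\vol(X)+2\nu\leq nv_3$. The private volumes add up to the volume of $\{\mu_+=1\}=\{\mu_-=0\}$, which is at least $\vol(X)-\nu$. If $n-b$ tetrahedra are efficient, then they also add up to at most $nv_3-b\delta$. Hence
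$b\delta\leq nv_3-\vol(X)+\nu\leq 2\big(nv_3-\vol(X)\big)$.
\end{proof}

A {\it gallery} is a walk from tetrahedron to tetrahedron through common faces. Lengths and distances count the faces crossed. A gallery {\it keeps} a corner if every face it crosses contains this corner, as carried along through the earlier faces. Given an integer $r$, a corner is {\it pinned} if some gallery of length at most $r$ keeps it, returns to this very corner, and has non-trivial holonomy in $\Gamma$. In that case the corner lies at a cusp, the holonomy is parabolic, and the label of the corner is its only fixed point.

Tetrahedra $\sigma$ and $\tau$ of two decompositions of $\widehat{X}$ {\it agree} if suitable lifts have the same labels under a bijection of their corners. Using this bijection, a gallery starting at $\sigma$ can be copied face by face to one starting at $\tau$, as long as the copy meets only tetrahedra. The next lemma shows that agreement spreads through efficient tetrahedra.

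\begin{lemma}\label{lemma2}
For every $r$ there is a $\delta$, independent of $X$, with the following property. Let $\sigma$ and $\tau$ agree, and let all $3$-cells within distance $2r$ of either be efficient tetrahedra. Let $\sigma'$ be within distance $r$ of $\sigma$. Suppose that each corner of $\sigma'$ is pinned, or is kept by a gallery of length at most $r$ from $\sigma$ to $\sigma'$.

Then the copies of all galleries of length at most $2r$ from $\sigma$ to $\sigma'$ end in the same tetrahedron $\tau'$, with the same bijection of corners. Under this bijection, $\tau'$ agrees with $\sigma'$, and pinned corners of $\sigma'$ correspond to pinned corners of $\tau'$.
\end{lemma}
\begin{proof}
Choose lifts of $\sigma$ and $\tau$ with the same labels. For a gallery $g$ of length at most $2r$ from $\sigma$, let $\sigma_g$ and $\tau_g$ be the straightened lifts reached along $g$ and along its copy. As $\delta\to 0$, the shapes of efficient tetrahedra tend to the regular shape. Adjacent ones lie on opposite sides of their common face, because both are positive. Normalize three vertices of the starting tetrahedron by an isometry. By induction on the length of $g$, both $\sigma_g$ and $\tau_g$ then tend, vertex by vertex, to the same regular tetrahedron. The rate depends only on $r$.

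Let $g$ and $g'$ both end at $\sigma'$, so that $\sigma_{g'}=\gamma\sigma_g$ for some $\gamma\in\Gamma$. Seen from the center of $\sigma_{g'}$, both $\tau_{g'}$ and $\gamma\tau_g$ are close to $\sigma_{g'}$ vertex by vertex. For small $\delta$ they overlap in volume more than $\delta$. By efficiency, they are the same lift of the same tetrahedron $\tau'$. The four vertices of $\sigma_{g'}$ are far apart, so
\begin{equation}\label{e1}
\tau_{g'}=\gamma\tau_g\quad\mbox{corner by corner.}
\end{equation}

Now fix $g$ of length at most $r$, and consider a corner of $\sigma'$. If it is kept by a gallery $g'$ from $\sigma$, then it has the same label in $\sigma_{g'}$ and $\tau_{g'}$. By (\ref{e1}), it has the same label in $\sigma_g$ and $\tau_g$. If it is pinned by a gallery $h$, apply (\ref{e1}) to $g'=gh$. The copy of $h$ pins the corresponding corner of $\tau'$ with the same holonomy $\gamma$, and both labels are the fixed point of $\gamma$.
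\end{proof}

We now construct the knot. Let $k$ be a large integer, $\omega=e^{2\pi i/3}$, and $\zeta=k+\omega$. Divide the triangular lattice with vertex set $\mathbb{Z}[\omega]$ by the maps $z\mapsto \pm z+\lambda$ with $\lambda\in 2\zeta\mathbb{Z}[\omega]$. The quotient is a simplicial triangulation of the $2$-sphere with $m=2|\zeta|^2+2=\Theta(k^2)$ vertices. Four of them have degree $3$, and all others have degree $6$.

Its medial graph is the image of the lines that run halfway between consecutive lattice lines. On the horizontal ones, the coefficient of $\omega$ lies in $\mathbb{Z}+\frac{1}{2}$, so the maps $z\mapsto -z$ and $z\mapsto z+2\zeta$ make them all equivalent. By symmetry, the medial graph consists of three closed curves, one for each direction. Deleting an edge of the triangulation smooths the corresponding crossing. Delete two edges, far from each other and from the vertices of degree $3$, so that the three curves merge into one. The resulting plane graph $G$ is $3$-connected, since the ends of each deleted edge are still joined by three internally disjoint paths. Let $L\subseteq S^3$ be an alternating knot whose projection is the medial graph of $G$. From now on, $X$ is the exterior of $L$.

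\begin{lemma}\label{lemma3}
$L$ is hyperbolic, and $\vol(X)\geq 10mv_3-O(\log k)$.
\end{lemma}
\begin{proof}
We use three known results.
\begin{itemize}
\item The medial graph of a $3$-connected plane graph $G$ is the $1$-skeleton of a right-angled ideal polyhedron $P$. The planes of the faces corresponding to vertices of $G$ bound a circle packing with contact graph $G$ \cite{brsc}.
\item If the projection of an alternating link is the $1$-skeleton of a right-angled ideal polyhedron $P$, then the link is hyperbolic \cite{me} and has volume at least $2\vol(P)$. This bound is due to Champanerkar, Kofman, and Purcell \cite{chkopu2} and rests on \cite{agstth}.
\item If a circle of a packing in the plane is surrounded by $s$ generations of circles in the hexagonal pattern, then the ratio of its radius to that of any neighbor is $1+O(1/s)$. This is due to He \cite{he}.
\end{itemize}
Place an ideal vertex of $P$ at $\infty$ in the upper half-space. Call a vertex of $G$ {\it exceptional} if its degree is not $6$, if it lies on a quadrilateral face, or if its circle passes through $\infty$. There are $O(1)$ exceptional vertices. For $s\geq 1$, there are $O(s)$ vertices at distance $s$ from this set, and each is surrounded by $\Omega(s)$ hexagonal generations once $s$ exceeds a constant.

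The polyhedron $P$ is the union of the cones from $\infty$ over its faces. If the sides of a face subtend central angles $2\theta_1,\ldots,2\theta_d$ in its circle, then the cone has volume $\sum_i\Lambda(\theta_i)$, where $\Lambda$ is the Lobachevsky function \cite[Chapter 7]{th}. For a hexagonal or triangular face at a large distance $s$ from the exceptional vertices, He's estimate gives $\theta_i=\pi/d+O(1/s)$. As $\sum_i\theta_i=\pi$, the linear terms cancel, and the volume is $d\Lambda(\pi/d)-O(1/s^2)$. We have $6\Lambda(\pi/6)=3v_3$ and $3\Lambda(\pi/3)=v_3$. There are $m-O(1)$ such hexagons and $2m-O(1)$ such triangles, so
$$\vol(P)\geq 5mv_3-O(1)-\sum_{s=1}^{m}O(1/s)=5mv_3-O(\log k).\qedhere$$
\end{proof}

The complement of $L$ is the union of two topological ideal polyhedra, one above and one below the projection sphere. Each has the projection of $L$ as its $1$-skeleton, and corresponding faces are glued \cite[Chapter 11]{pu}. Cone them from interior points $N$ and $S$. This gives one bipyramid for each face of the projection. Cut the bipyramid of each triangular face of $G$ into two tetrahedra. Cut every other bipyramid, over a $d$-gon, into $d$ tetrahedra around an edge from $N$ to $S$. We obtain a decomposition ${\cal S}$ of $\widehat{X}$ into at most $6m+2\cdot 2m=10m$ tetrahedra, in which every edge has degree $O(1)$.

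For every vertex $x$ of $G$, let $\alpha_x$ be the edge from $N$ to $S$ in its bipyramid, and fix a tetrahedron $\sigma_x$ containing $\alpha_x$. There is an absolute constant $r$ such that
\begin{enumerate}[(i)]
\item the two corners of $\sigma_x$ at the cusp are pinned, and
\item for adjacent vertices $x$ and $y$ of $G$, there are galleries of length at most $r$ from $\sigma_x$ to $\sigma_y$, one keeping the corner $N$ and one keeping the corner $S$.
\end{enumerate}
For (i), note that the ideal vertices of the two polyhedra tile $\partial X$ by squares, which ${\cal S}$ cuts into $O(1)$ triangles each. A meridian around an edge of the projection runs through just two squares, and every square meets such a meridian. For (ii), note that the faces corresponding to $x$ and $y$ share an ideal vertex in both polyhedra. We fix this $r$, and the $\delta$ that Lemma \ref{lemma2} provides for it.

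Next we turn ${\cal S}$ into a triangulation of $M$. Fix one tetrahedron $\sigma^*=\sigma_x$. Let $C$ be a short segment of a tubular neighborhood of $L$ at a cusp corner of $\sigma^*$, chosen so that it meets $O(1)$ tetrahedra. Join $\partial C$ to $N$ and $S$ by disjoint arcs $p_N$ and $p_S$ in $\sigma^*$. These arcs define the labels of $N$ and $S$ in ${\cal S}$. Replace the ball $C$ by a copy $C'$ of $M$ minus an open ball. This turns $S^3$ into $M$.

A theorem of Myers \cite{my} provides two disjoint proper arcs in $C'$, with any prescribed endpoints, whose union $J$ has an irreducible and $\partial$-irreducible exterior. Let one of them join $p_N$ to one end of $L\setminus C$, and let the other join the remaining end to $p_S$. Then
$$A=p_N\cup J\cup (L\setminus C)\cup p_S$$
is an arc from $N$ to $S$. Let $V$ be a thin regular neighborhood of $C'\cup A$, and let $F=\partial V$. The surface $F$ is a torus, and its other side is $X$.

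Extend both ends of $A$ straight to $F$, obtaining a proper arc $\beta$ in $V$. The exterior of $\beta$ in $V$ arises from the exterior of $J$ by identifying two meridional annuli, and both are essential in the boundary. This manifold is again irreducible and $\partial$-irreducible. Indeed, circles and inessential arcs in which a sphere or a compressing disc meets the identified annulus can be removed in the usual way. An outermost spanning arc would give a disc in the exterior of $J$ whose boundary crosses a meridian exactly once, which is impossible.

Collapsing the arc $A$ to a point $o$ gives $M$ again. Outside $O(1)$ tetrahedra around $\sigma^*$, this space is ${\cal S}$ with its three vertices identified. The remaining part is one of finitely many compact polyhedra that do not depend on $k$. Triangulate it, and extend the subdivision of its frontier by coning to the $O(1)$ tetrahedra that share an edge with it. This creates $O_M(1)$ new vertices. Merge them with $o$ one at a time by inserting a pillow with a pre-drilled tube \cite{we}, which is dual to Matveev's arch construction \cite{ma}. Each insertion costs $O(1)$ tetrahedra and takes place next to an edge joining $o$ to the new vertex. We obtain a one-vertex triangulation $T_0$ of $M$ with
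\begin{equation}\label{e2}
|T_0|\leq 10m+O_M(1).
\end{equation}
It contains all but $O(1)$ tetrahedra of ${\cal S}$, and $F$ meets each of these in one triangle at each corner.

We now describe the structure that Pachner moves will preserve. Let $T$ be any triangulation of $M$ having $o$ as a vertex. Let $X$ be embedded in $M\setminus\{o\}$ so that $F=\partial X$ is in general position with respect to $T$, and let $V$ be the other side of $F$. An isotopy of $F$ always carries the embedding of $X$ along. Recall that $F$ is {\it normal} if it meets every tetrahedron in triangles that cut off a corner and quadrilaterals that separate two corners from the other two.

A tetrahedron of $T$ {\it survives} if $F$ meets it only in such triangles, possibly none, and its central piece lies in $X$. In $\widehat{X}=X/F$, this piece is a tetrahedron. So labels, agreement, and pinned corners are defined for surviving tetrahedra, using galleries of surviving tetrahedra. If $F$ is normal, then every other piece of $X$ has at most three corners in $\widehat{X}$. In that case the pieces form a decomposition with at most $|T|$ tetrahedra, and we call a tetrahedron of $T$ {\it inefficient} unless it survives and its central piece is efficient.

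A {\it witness} is an edge $e$ of $T$ with both ends at $o$ such that
\begin{itemize}
\item $e$ meets $F$ in exactly two points,
\item the arc $e\cap X$ is not homotopic in $X$, with fixed ends, into $F$, and
\item the exterior of the arc $e\cap V$ in $V$ is irreducible and $\partial$-irreducible.
\end{itemize}
A vertex $x$ of $G$ is {\it held} if $\sigma_x$ is efficient in ${\cal S}$, and $T$ has a surviving tetrahedron $\tau_x$ that agrees with $\sigma_x$, in which the edge corresponding to $\alpha_x$ is a witness and the two other corners are pinned. Distinct efficient tetrahedra have distinct straightenings, so $x\mapsto\tau_x$ is injective. Hence
\begin{equation}\label{e3}
\mbox{each tetrahedron of $T$ is within distance $2r$ of $\tau_x$ for only $O(1)$ held vertices $x$.}
\end{equation}
By Lemmas \ref{lemma1} and \ref{lemma3}, all but $O(\log k)$ tetrahedra of ${\cal S}$ are efficient. If $\sigma_x$ is efficient and far from $\sigma^*$, then $\alpha_x$ is a witness in $T_0$, because its two labels differ and its part in $V$ has the same exterior as $\beta$. By (i), it follows that $m-O(\log k)$ vertices are held in $T_0$.

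Witnesses allow us to normalize $F$, even though $F$ is compressible in $M$.

\begin{lemma}\label{lemma4}
If some vertex is held, then $F$ is isotopic in $M\setminus\{o\}$ to a normal torus $F'$ with the following property. If $x$ is held for $F$, and all tetrahedra within distance $r$ of $\tau_x$ survive for $F'$, then $x$ is held for $F'$.
\end{lemma}
\begin{proof}
Let $e$ be a witness. The twice punctured torus $F\setminus e$ is incompressible in $V\setminus e$ by the third condition. A disc in $X\setminus e$ with boundary on $F$ cuts a ball off $X$, since $X$ is irreducible and $\partial$-irreducible. By the second condition, this ball misses $e$. So $F\setminus e$ is incompressible on both sides, and both sides are irreducible. Consequently, $M\setminus e$ is irreducible, and
\begin{equation}\label{e4}
\pi_1(X\setminus e)\to\pi_1(M\setminus e)\mbox{ is injective.}
\end{equation}

Let $\Theta$ be the union of all witnesses. It is connected, as they all contain $o$. Consider the images of $F$ in general position under ambient isotopies that fix a neighborhood of $\Theta$. Such isotopies preserve the witnesses. Among these images, choose $F'$ with the fewest points on edges and, subject to this, the fewest curves of intersection with faces.

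By the normalization procedure of Kneser and Haken \cite[Section 3.3]{ma}, if $F'$ is not normal, then there is a disc $D$ of one of the following two kinds.

\medskip

\noindent {\bf Case 1} {\it $D$ misses the $1$-skeleton, $D\cap F'=\partial D$, and $D$ either lies in a face or compresses the part of $F'$ in a tetrahedron.}

\medskip

\noindent By incompressibility, $\partial D$ bounds a disc $D'$ in the torus $F'$, and $D'$ misses every witness. The sphere $D\cup D'$ bounds a ball that misses $e$, and hence misses $\Theta$. The rest of $F'$ is connected and meets $e$, so it lies outside this ball. Pushing $D'$ across the ball contradicts the choice of $F'$.

\medskip

\noindent {\bf Case 2} {\it $\partial D$ consists of an arc in $F'$ and a segment of an edge between consecutive points of $F'$, and $D$ is otherwise disjoint from $F'$ and the $1$-skeleton.}

\medskip

\noindent The only such segment of a witness is its arc in $X$, which is not homotopic into $F'$. So the edge is not in $\Theta$, and pushing $F'$ across $D$ again contradicts the choice of $F'$.

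\medskip

\noindent Thus $F'$ is normal. Write $F'=f(F)$, where $f$ is the end of the isotopy.

Let $x$ be as in the statement, and let $e$ be the witness in $\tau_x$. Choose a base point in $\tau_x$ so close to $e\cap X$ that the isotopy fixes it. It lies in the central piece for both $F$ and $F'$. The labels at the two ends of $e$ are determined by the arc $e\cap X$, and do not change.

Consider one of the two other corners and a gallery that pins it for $F$. Let $\ell$ and $\ell'$ be based loops that avoid the $1$-skeleton and follow this gallery through the central pieces for $F$ and $F'$, respectively. The loops $f(\ell)$, $\ell$, and $\ell'$ are homotopic in $M\setminus e$. Both $f(\ell)$ and $\ell'$ lie in $f(X)\setminus e$, so (\ref{e4}) makes them homotopic in $f(X)$. Hence the gallery has the same holonomy as before. The corner is still pinned and has the same label.
\end{proof}

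The set of held vertices can only end near inefficient tetrahedra.

\begin{lemma}\label{lemma5}
Let $F$ be normal, and let $x$ be held. If all tetrahedra within distance $2r$ of $\sigma_x$ in ${\cal S}$ and of $\tau_x$ in $T$ are efficient, then every neighbor $y$ of $x$ in $G$ is held.
\end{lemma}
\begin{proof}
By (i), (ii), and Lemma \ref{lemma2}, some surviving tetrahedron $\tau_y$ agrees with $\sigma_y$ and has the required pinned corners. Let $e$ and $e'$ be the edges of $\tau_x$ and $\tau_y$ that correspond to $\alpha_x$ and $\alpha_y$. It remains to show that $e'$ is a witness, and we may assume $e'\neq e$.

The copies of the two galleries in (ii) keep the two corners at the ends of $e$, and carry them to the ends of $e'$. So both ends of $e'$ are at $o$. Since $o\in V$ and $e$ meets $F$ twice, exactly one triangle of $F$ cuts off each of these two corners of $\tau_x$. The number of triangles at a corner does not change across a face between surviving tetrahedra. Hence $e'$ meets $F$ exactly twice. Its arc in $X$ is not homotopic into $F$, because its two labels differ.

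Along each of the two galleries, the single triangles at the kept corner contain a path in $F$ from an end of $e\cap V$ to an end of $e'\cap V$. We may choose the interior of this path to avoid the $1$-skeleton. The cone from $o$ over the path lies in $V$. Move first one half and then the other half of $e\cap V$ across these cones, triangle by triangle. This is an ambient isotopy of $V$ that takes $e\cap V$ to $e'\cap V$. So the two arcs have homeomorphic exteriors.
\end{proof}

We also need an isoperimetric inequality for $G$.

\begin{lemma}\label{lemma6}
If $U\subseteq V(G)$ and $m/2\leq |U|\leq 3m/4$, then $\Omega(k)$ vertices of $U$ have a neighbor outside $U$.
\end{lemma}
\begin{proof}
Let $W$ be the preimage of $U$ in the group $Z=\mathbb{Z}[\omega]/2\zeta\mathbb{Z}[\omega]$. The average of $|(W+z)\setminus W|$ over $z\in Z$ is $|W|(1-|W|/|Z|)=\Omega(k^2)$. Every $z$ is a sum of $O(k)$ sixth roots of unity, so one of these roots $u$ satisfies $|(W+u)\setminus W|=\Omega(k)$. The map $Z\to V(G)$ is at most two-to-one, and only two edges were deleted.
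\end{proof}

Let $\epsilon>0$ be a small absolute constant, and let $k$ be large in terms of $\epsilon$ and $M$. Let ${\cal R}$ be the set of triangulations that can be reached from $T_0$ by Pachner moves without exceeding $|T_0|+\epsilon k$ tetrahedra. We claim that every $T\in{\cal R}$ has a normal torus $F$ as above for which at least $3m/4$ vertices of $G$ are held.

We use induction on the number of moves. First, $T$ has a torus $F$, possibly not normal, for which $3m/4-O(1)$ vertices are held. We have seen this for $T_0$. Otherwise, take the torus of the preceding triangulation and perform the move in general position with respect to it. A held vertex $x$ stays held unless the move involves a tetrahedron within distance $r$ of $\tau_x$. By (\ref{e3}), only $O(1)$ vertices are lost.

Now normalize $F$ by Lemma \ref{lemma4}. By Lemmas \ref{lemma1} and \ref{lemma3} and (\ref{e2}), the number of inefficient tetrahedra in $T$ and ${\cal S}$ together is at most
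$$O(\epsilon k+\log k)+O_M(1)=O(\epsilon k).$$
This count includes all tetrahedra of $T$ that do not survive. By Lemma \ref{lemma4} and (\ref{e3}), the set $U$ of vertices held after normalization therefore satisfies
$$|U|\geq 3m/4-O(\epsilon k)\geq m/2.$$
By Lemma \ref{lemma5} and (\ref{e3}), only $O(\epsilon k)$ vertices of $U$ have a neighbor outside $U$. For small $\epsilon$, Lemma \ref{lemma6} forces $|U|>3m/4$, which proves the claim.

By the claim and Lemma \ref{lemma1}, every triangulation in ${\cal R}$ has at least $\vol(X)/v_3\geq 10m-O(\log k)$ tetrahedra. Choose a one-vertex triangulation $T\in{\cal R}$ with as few tetrahedra as possible. Then $|T|\leq |T_0|$ and $|T|=\Theta(k^2)$. No smaller one-vertex triangulation $T'$ lies in ${\cal R}$, so every sequence of Pachner moves from $T$ to $T'$ exceeds $|T_0|+\epsilon k$ tetrahedra. Thus
$$\exc(T,T')>\epsilon k=\Omega\big(\sqrt{|T|}\big),$$
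and Theorem \ref{theorem1} follows. $\Box$

\section{Proof of Theorem \ref{theorem2}}\label{sec3}

We use a manifold with two different tilings by regular ideal tetrahedra, and replace the sphere by an expander.

The group ${\rm PGL}_2(\mathbb{Z}[\omega])$ preserves a tiling ${\cal U}$ of $\mathbb{H}^3$ by regular ideal tetrahedra. It acts transitively on the ideal vertices, and the link of $\infty$ is the triangular lattice $\mathbb{Z}[\omega]$. Let ${\cal U}'$ be the image of ${\cal U}$ under $z\mapsto 7z$. The principal congruence subgroup $\Gamma(7)$ of ${\rm PSL}_2(\mathbb{Z}[\omega])$ is torsion-free. It preserves both tilings, because conjugation by $z\mapsto z/7$ keeps its entries integral. The manifold $\mathbb{H}^3/\Gamma(7)$ has more than one cusp, and every vertex link of ${\cal U}/\Gamma(7)$ is the lattice $\mathbb{Z}[\omega]$ modulo $7\mathbb{Z}[\omega]$.

The element $\gamma:z\mapsto z+7$ defines a slope of length $7>2\pi$ on the horospherical torus at height $1$. By the $2\pi$-theorem of Gromov and Thurston \cite{blho}, filling this slope gives a cusped manifold with a complete negatively curved metric of finite volume. Cooper, Long, and Reid \cite{colore} proved that a compact irreducible $3$-manifold with non-empty incompressible boundary is either covered by the product of a torus and an interval, or has a finite cover whose fundamental group maps onto the free group $F_2$ of rank two. The second alternative holds for our filled manifold. Hence some subgroup $\Gamma_0$ of finite index in $\Gamma(7)$ maps onto $F_2$ with a kernel $K$ that contains $\gamma$.

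Take a sequence of subgroups of finite index in $F_2$ whose Schreier graphs are expanders \cite{lu}. Let $\Gamma$ be the preimage in $\Gamma_0$ of one of them, and let
$$T={\cal U}/\Gamma\qquad\mbox{and}\qquad T'={\cal U}'/\Gamma.$$
Both are ideal triangulations of $\mathbb{H}^3/\Gamma$ with $n=\vol(\mathbb{H}^3/\Gamma)/v_3$ tetrahedra. This is the minimum by Lemma \ref{lemma1}, and all their tetrahedra are efficient. The following statements hold with constants that do not depend on $\Gamma$.
\begin{enumerate}[(i)]
\item $T$ and $T'$ are not isomorphic. Since $\gamma\in\Gamma$, some vertex link of $T'$ has an edge that is a loop, while no vertex link of $T$ has one.
\item For some $r$, every corner of $T$ is pinned. Indeed, $\Gamma_0$ has finitely many orbits of corners in ${\cal U}$. Each of its cusp stabilizers is isomorphic to $\mathbb{Z}^2$, and so meets $K\subseteq\Gamma$ non-trivially.
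\item The dual graph of $T$ is an expander. It covers the fixed connected dual graph of ${\cal U}/\Gamma_0$. A fibre is the vertex set of the Schreier graph, whose edges are realized by the lifts of two fixed closed walks.
\end{enumerate}

Let $T=T_0,T_1,\ldots,T_\ell$ be a sequence of $2$-$3$ and $3$-$2$ moves that ends in a copy of $T'$. Let $U_i$ be the set of tetrahedra of $T$ that agree with a tetrahedron of $T_i$. Then $|U_0|=n$, and each move lowers $|U_i|$ by at most $3$. By Mostow--Prasad rigidity, the straightening of $T_\ell$ is a tiling by regular ideal tetrahedra that is isomorphic to $T'$. Such a tiling is determined by any one of its tetrahedra, so (i) gives $U_\ell=\emptyset$.

Let $j$ be the first index with $|U_j|\leq n/2$. Then $|U_j|\geq n/2-3$, and by (iii), $\Omega(n)$ tetrahedra in $U_j$ have a neighbor outside $U_j$. By (ii) and Lemma \ref{lemma2}, each of the corresponding tetrahedra of $T_j$ is within distance $2r$ of one that is not efficient. So $\Omega(n)$ tetrahedra of $T_j$ are not efficient. By Lemma \ref{lemma1}, their number is at most $2v_3(|T_j|-n)/\delta$. Hence $|T_j|\geq n+\Omega(n)$, and Theorem \ref{theorem2} follows. $\Box$

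\end{document}
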